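\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf 1}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{\scshape Optimal delocalization and the Gumbel law\\ for the weakly disordered Anderson model}
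\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Anderson model with Gaussian potential on the discrete torus of side $L$ and volume $N=L^d$, in any dimension $d\ge2$. The disorder satisfies $L^{-1/2+\eps}\le\lambda\le L^{-\eps}$, so the side may exceed the mean free path by any power of $1/\lambda$. We prove that bulk eigenfunctions have supremum norm $O(\sqrt{\log N/N})$ with arbitrarily high polynomial probability, and we find the sharp constant. We also prove that the largest entry of the eigenfunctions in a spectral window has Gumbel fluctuations, with the same centering as independent Gaussians. The main tool is an approximate Wick rule for products of four eigenfunctions. It allows a small part of the potential to be exchanged for a GOE matrix, after which a sign symmetry turns eigenfunction entries into Rademacher sums.
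\end{abstract}

\tableofcontents

\section{Introduction}

Consider a disordered sample that is much larger than the mean free path and much smaller than the localization length. It is expected to behave like a matrix from the Gaussian Orthogonal Ensemble (GOE), and its eigenfunctions should resemble Gaussian random waves \cite{Berry,Mirlin}. The supremum norm is a demanding test of this prediction, since it is decided by events of polynomially small probability.

For the GOE the answer is explicit. The eigenvectors $u_1,\dots,u_N$ form a Haar orthogonal matrix, and Jiang \cite{Jiang} showed that
\begin{equation}\label{jiang}
\P\Big(N\max_i\|u_i\|_\infty^2-4\log N+\log\log N+\log 2\pi\le 2y\Big)\longrightarrow \exp(-e^{-y}).
\end{equation}
Benigni and Lopatto \cite{BL} obtained the rate $\sqrt{\log N/N}$ and sharp upper bounds for generalized Wigner matrices, and raised the question of how universal \eqref{jiang} is. Those matrices have of order $N^2$ independent entries and no geometry. Here we answer the question for the Anderson model \cite{Anderson}, which has nearest-neighbor hopping and one random variable per site.

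\subsection{Main results}

\begin{defn}\label{model}
Fix $d\ge2$ and $\eps>0$. Let $A$ be the adjacency matrix of $(\Z/L\Z)^d$, let $N=L^d$, and let $V$ be diagonal with independent standard Gaussian entries. Set
\[
H=A+\lambda V,\qquad L^{-1/2+\eps}\le\lambda\le L^{-\eps}.
\]
Its eigenvalues, which are almost surely simple, are denoted by $\mu_i$, and its normalized eigenfunctions by $u_i$.
\end{defn}

Fix a compact interval $I\subset(-2d,2d)$ containing neither $0$ nor a point of $2d+4\Z$. Let $\varrho$ be the density of states of the adjacency operator of $\Z^d$. For an interval $J=J_L\subset I$ with $|J|\ge N^{-1+\eps}$, put
\[
\cM_J=N\max_{\mu_i\in J}\|u_i\|_\infty^2,\qquad \fn=N^2\int_J\varrho(E)\,\dd E .
\]
To leading order, $\fn$ is the number of entries in the maximum. The first theorem gives the optimal rate, together with the Gaussian tail exponent.

\begin{thm}\label{t:tail}
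For every $D>0$ there is $C>0$ such that, for large $L$ and all $t\ge0$,
\[
\P(\cM_J>t)\le(\log N)^C\,\fn\, e^{-t/2}+N^{-D}.
\]
In particular, for any $\kappa>0$ and large $L$, with probability at least $1-N^{-D}$ every eigenfunction with eigenvalue in $I$ satisfies $\|u_i\|_\infty\le\sqrt{(4+2D+\kappa)\log N/N}$.
\end{thm}

The second theorem identifies the fluctuations.

\begin{thm}\label{t:gumbel}
Let $t_y=2\log\fn-\log\log\fn-\log\pi+2y$. For every $y\in\mathbb R$,
\[
\lim_{L\to\infty}\P(\cM_J\le t_y)=\exp(-e^{-y}).
\]
\end{thm}

For $\fn=N^2$ this is the centering in \eqref{jiang}. The constants $4$ and $2$ of \cite{BL} therefore reappear.

\begin{cor}\label{c:const}
We have $\cM_I/\log N\to4$ in probability. If $u$ is the eigenfunction whose eigenvalue is closest to a given $E$ in the interior of $I$, then for every $\kappa>0$ there is $c>0$ such that $\P(N\|u\|_\infty^2>(2+\kappa)\log N)\le N^{-c}$ for large $L$.
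\end{cor}

The lower bound on $\lambda$ says that the mean free path $\lambda^{-2}$ is much smaller than $L$. The upper bound permits $L=\lambda^{-K}$ for any fixed $K>2$. We do not treat fixed $\lambda$, non-Gaussian potentials, or the excluded energies.

\subsection{Background}

For Wigner matrices, delocalization up to logarithmic factors goes back to Erd\H os, Schlein and Yau \cite{ESY}. Vu and Wang \cite{VW} reached the optimal bulk rate for bounded entries, and \cite{BL} treated generalized Wigner matrices throughout the spectrum. Gumbel laws were proved in 2026 by Benigni and Lopatto \cite{BL2}, by Bao, Bucht and Schnelli \cite{BBS} at the edge, and by Osman \cite{Osman}, whose results include the maximum over the eigenbasis. All of these concern mean-field matrices.

For random band matrices, delocalization in the conjectured range of band widths was proved, with a loss $N^{\eps}$, by Yau and Yin \cite{YY} and by Dubova, Yang, Yau and Yin \cite{DYYY}. See \cite{LY,Fu} for recent work on band and block Anderson models.

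For the Anderson model itself, lower bounds on the localization length near the kinetic scale $\lambda^{-2}$ are due to Schlag, Shubin and Wolff \cite{SSW} and to Chen \cite{Chen}. Erd\H os, Salmhofer and Yau \cite{ESalY} proved diffusion slightly beyond the kinetic time. The closest work to ours is by Black, Drogin and Hern\'andez \cite{BDH}, who control the resolvent down to $\Im z\approx\lambda^{2+\kappa_d}$ with $\kappa_d\le1/2$. A resolvent bound at height $\eta$ gives only $\|u\|_\infty^2\lesssim\eta$. Two recent preprints \cite{OAI} announce, for uniform potentials, absolutely continuous spectrum at fixed weak disorder for $d\ge3$ and pure point spectrum for $d=2$. Their main theorems concern the spectral type in infinite volume, and we do not use them.

Relative to these works, the new features are the following.
\begin{itemize}
\item \emph{The optimal rate for a lattice Schr\"odinger operator.} Theorem \ref{t:tail} has no loss beyond the necessary factor $\sqrt{\log N}$.
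\item \emph{Sharp constants and fluctuations outside the mean-field setting.} Theorem \ref{t:gumbel} holds even though nearby entries of an eigenfunction have correlations of order one.
\end{itemize}

\subsection{Proof strategy}

\paragraph{Step 1: Local law and Wick rule.} We generate the potential by Brownian motions and follow the resolvent $G$ along characteristics, as in \cite{vSW,YY}. As in \cite{BDH}, fluctuations are controlled by $\sum_y|G_{xy}|^4$. To close the estimates we view $|G_{xy}|^2$ as conductances and track the inverse of the associated Laplacian, whose evolution is linear to leading order. (Effective resistances play a related role in \cite{DSZ}.)

A local law cannot see the sharp constant. The key additional input is Proposition \ref{p:wick}, which implies
\[
\sum_xu_i(x)u_j(x)u_k(x)u_l(x)=N^{-1}\big(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}+O(N^{-c})\big)
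\]
for all bulk eigenfunctions. In the eigenbasis, a diagonal Gaussian matrix therefore has almost the covariance of a GOE matrix plus a scalar. It is essential that the exponent in that proposition stays fixed as the spectral scale approaches $1/N$. The proof uses a two-resolvent bound of the kind employed for eigenstate thermalization in \cite{CES}.

\paragraph{Step 2: Relaxation by a GOE perturbation.} Let $H'$ be the Anderson Hamiltonian with a part of the potential, of variance $N^{-1+\delta}$, removed, and add a GOE matrix in its place. The law of the sum is unchanged when we flip the signs of eigenvectors of $H'$. Each eigenfunction entry is thus a Rademacher sum with small coefficients. This replaces the eigenvector moment flow used in \cite{BL}, and it gives lower bounds as well as upper bounds.

\paragraph{Step 3: Regularization and comparison.} Following \cite{BL}, we replace eigenfunction entries by resolvents below the level spacing, and the maximum by the free energy observable of \cite{LLM}. Moment matching is not available, so we interpolate between the two Gaussian perturbations. The error is exactly the deviation from the Wick rule.

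\subsection{Outline of the paper}
Section \ref{s:prelim} states the a priori estimates. Sections \ref{s:goe} and \ref{s:reg} analyze the GOE perturbation and the regularized maxima, and Section \ref{s:main} proves the main results. Appendix \ref{a:local} proves the local law, Appendix \ref{a:wick} the Wick rule, and Appendix \ref{a:free} some deterministic estimates.

\section{Preliminaries}\label{s:prelim}

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $N^{-D}$ for every $D$ and large $N$. We write $X\prec Y$ if $|X|\le N^\kappa Y$ w.o.p.\ for every $\kappa>0$. Our quantities are w.o.p.\ H\"older continuous in their continuous parameters, with constants polynomial in $N$. By a net argument, $\prec$ bounds therefore hold simultaneously in these parameters. We apply results on intervals slightly larger than $I$ without comment. This happens boundedly many times, inside one fixed admissible interval.

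Functions on the torus are identified with diagonal matrices, and $x-y$ denotes a shortest representative in $\Z^d$. We write $\langle S\rangle=N^{-1}\tr S$, and $S\circ S'$ for the entrywise product. We often use the Ward identity $\sum_y|G_{xy}|^2=\Im G_{xx}/\Im z$.

\begin{lem}\label{l:mart}
Let $\dd\mathsf M=\sum_k\mathsf N_k\,\dd\beta_k$ and $\mathsf M_0=0$, where the $\beta_k$ are independent Brownian motions and the $\mathsf N_k$ are adapted complex symmetric matrices of size at most $N$. If $T$ is a stopping time, $\vartheta$ is deterministic and $\int_0^T\|\sum_k\mathsf N_k^*\mathsf N_k\|\le\vartheta^2$ w.o.p., then $\sup_{s\le T}\|\mathsf M_s\|\prec\vartheta$. In particular, $\|K\|\prec\|\E K^2\|^{1/2}$ for a centered real symmetric Gaussian matrix $K$.
\end{lem}

\begin{proof}
By stopping, scaling and taking real and imaginary parts, assume that $\vartheta=1$, that the bound is almost sure, and that $\mathsf N_k$ is real. Use It\^o's formula and $\tr\mathsf M^j\mathsf N\mathsf M^{2p-2-j}\mathsf N\le\tr\mathsf M^{2p-2}\mathsf N^2$. They show that $(N+\tr\mathsf M^{2p})\exp(-2p^2\int\|\sum_k\mathsf N_k^2\|)$ is a positive supermartingale. Apply the maximal inequality with $p$ large.
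\end{proof}

\subsection{The free operator}
Let $e(p)=2\sum_j\cos p_j$, and let
\[
R_x(z)=\int_{[-\pi,\pi]^d}\frac{e^{\I p\cdot x}}{e(p)-z}\frac{\dd p}{(2\pi)^d}
\]
be the Green's function of $\Z^d$, extended to real $z$ from above. Then $\varrho=\pi^{-1}\Im R_0$. The random wave at energy $E$ has covariance $r_E(x)=\Im R_x(E)/\Im R_0(E)$. The next lemma is proved in Appendix \ref{a:free}.

\begin{lem}\label{l:free}
Let all spectral parameters have real part in $I$ and bounded nonnegative imaginary part.
\begin{enumerate}
\item We have $|R_x(z)|\lesssim(1+|x|)^{-c}$, $|R_x(z)-R_x(z')|\lesssim|z-z'|^c$ and $\Im R_0(z)\ge c$. Also $|r_E(x)|\le1-c$ for $x\ne0$.
\item If $\gamma=\Im w\gtrsim\lambda^2$, then $M=(A-w)^{-1}$ satisfies $M_{xy}=R_{x-y}(w)+O(N^{-10})$ and $\gamma\sum_y|M_{xy}|^4\lesssim\gamma^{c}$.
\item Suppose $\Im w\asymp\Im w'\asymp\gamma$ with $\lambda^2\lesssim\gamma\lesssim\lambda$. For $p,q$ in the dual torus, with $q\in[-\pi,\pi]^d$,
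\[
\frac\gamma N\sum_p\Big|\frac1{e(p)-w}-\frac1{e(p+q)-w'}\Big|^2\gtrsim\min\Big(1,\frac{|q|^2+|\Re(w-w')|^2}{\gamma^2}\Big).
\]
\end{enumerate}
\end{lem}

\subsection{Local law and Wick rule}
Let $H(v)=A+B(v)$, where $B$ is diagonal with independent standard Brownian entries, and let $G(z)=(H(v)-z)^{-1}$. Then $H(\lambda^2)$ has the law of $H$, and w.o.p.\ $\|H(v)\|\le2d+1$ for $v\le\lambda^2$.

\begin{prop}\label{p:local}
There is $c_0>0$ such that, for every $\delta>0$,
\[
\max_{x,y}|G_{xy}(z)-R_{x-y}(z)|\prec N^{-c_0}+(N\Im z)^{-1/2}
\]
uniformly in $v\in[\lambda^2/2,\lambda^2]$, $\Re z\in I$ and $N^{-1+\delta}\le\Im z\le C$.
\end{prop}

Since $u_i(x)^2\le\eta\Im G_{xx}(\mu_i+\I\eta)$, this gives $N u_i(x)^2\prec1$ for $\mu_i\in I$. Given a scale $\nu\ge N^{-1+\delta}$, define
\[
P_E=\sum_{0\le j\le\log_2(1/\nu)}\Im G(E+\I2^j\nu).
\]
By the spectral theorem and Proposition \ref{p:local}, w.o.p.
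\begin{equation}\label{Pbounds}
|G(E+\I\eta)|\lesssim P_E\ \ (\eta\ge\nu),\qquad\|P_E\|\lesssim\nu^{-1},\qquad(P_E)_{xx}\prec1,\qquad\|P_E\|_\HS^2\prec N/\nu .
\end{equation}
A \emph{propagator at scale $\nu$} is a matrix $G(z)$ or $\overline{G(z)}$ with $\Re z\in I$ and $\nu\le\Im z\le C$. By \eqref{Pbounds}, it equals $P_E^{1/2}\Gamma P_E^{1/2}$ with $E=\Re z$ and $\|\Gamma\|\lesssim1$.

Introduce the symmetric tensor
\[
\cT_{abcd}=\one_{a=b=c=d}-N^{-1}(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}).
\]
Contracting two of its indices with a symmetric matrix $S$ gives $F(S)=\diag S-\langle S\rangle-2S/N$. Let $\fa(v,\nu)$ be the supremum of the Euclidean norms of
\begin{equation}\label{vertices}
\big(P_{E_1}^{1/2}\otimes\dots\otimes P_{E_4}^{1/2}\big)\cT,\qquad P_{E_1}^{1/2}F(S)P_{E_2}^{1/2},\qquad\tr S'F(S)
\end{equation}
over $E_j\in I$ and propagators $S,S'$ at scale $\nu$.

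\begin{prop}[Wick rule]\label{p:wick}
There is $a>0$ such that, with $\nu_1=N^{-1+a}$ and for every $\delta\in(0,a)$,
\[
\fa(v,\nu)\prec N^{1-a}\qquad\text{uniformly in }v\in[\lambda^2-\nu_1,\lambda^2],\quad\nu\in[N^{-1+\delta},\nu_1].
\]
\end{prop}

We also need a standard consequence of local laws, proved in Appendix \ref{a:free}.

\begin{lem}\label{l:count}
Suppose the resolvent of a real symmetric matrix of bounded norm satisfies $|G_{xy}(z)-R_{x-y}(z)|\le\epsilon\le1$ for all $x,y$, $\Re z\in I$ and $N^{-1}\le\eta\le\Im z\le1$. Then for every interval $B\subset I$,
\[
\Big|\sum_{\mu_i\in B}u_i(x)u_i(y)-\int_B\varrho(E)r_E(x-y)\,\dd E\Big|\lesssim|B|(\epsilon+\eta^c)+\eta\log N .
\]
\end{lem}

\subsection{The interpolation}
Until the end of Section \ref{s:main}, $\delta>0$ is fixed and sufficiently small in terms of $a,c_0,\eps$. Set
\[
n=N^\delta,\qquad\sigma=\frac nN,\qquad\eta_*=\frac{n^2}N,\qquad\ell=\frac{n^{-3}}N,\qquad\eta_0=\frac{n^{-5}}N .
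\]
Let $H'=H(\lambda^2-\sigma)$, with resolvent $G'$, eigenvalues $\mu'_b$ and eigenvectors $u'_b$. Let $W$ be a GOE matrix with variances $(1+\delta_{xy})/N$, and let $g_0$ be a standard Gaussian. With $H',V,W,g_0$ independent, define for $\theta\in[0,1]$
\[
H^\theta=H'+\sqrt\sigma\,\Xi,\qquad\Xi=\sqrt\theta\,V+\sqrt{1-\theta}\,(W+N^{-1/2}g_0).
\]
Thus $H^1$ has the law of $H$. The covariance tensors of $V$ and of $W+N^{-1/2}g_0$ differ by exactly $\cT$.

\begin{lem}\label{l:pert}
Let $G^\theta$ be the resolvent of $H^\theta$, and form $P=P_E$ from $H'$ at scale $\eta_*$. Uniformly in $\theta$, $E\in I$ and $\eta\in[\eta_*,1]$,
\begin{gather}
|G^\theta_{xy}(E+\I\eta)-R_{x-y}(E+\I\eta)|\prec n^{-1/2},\label{lltheta}\\
G^\theta(E+\I\eta_0)=G'(E+\I\eta_*)+P^{1/2}\Gamma P^{1/2}\quad\text{with}\quad\|\Gamma\|_\HS\prec n^8.\label{rep}
\end{gather}
\end{lem}

\begin{proof}
Condition on $H'$ and put $K=\sqrt\sigma P^{1/2}\Xi P^{1/2}$. We have $\E\,\Xi P\Xi=\theta\diag P+(1-\theta)(\langle P\rangle+2P/N)$, whose norm is $\prec1$. Lemma \ref{l:mart} gives $\|K\|\prec(\sigma/\eta_*)^{1/2}=n^{-1/2}$, and Gaussian moment bounds give $\|K\|_\HS^2\prec\sigma N=n$. Writing $G'(E+\I\eta)=P^{1/2}\Gamma_0P^{1/2}$, we get
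\begin{equation}\label{born}
G^\theta(E+\I\eta)=G'(E+\I\eta)-P^{1/2}\,\Gamma_0K(1+\Gamma_0K)^{-1}\Gamma_0\,P^{1/2}.
\end{equation}
Together with Proposition \ref{p:local}, this proves \eqref{lltheta}. For $z=E+\I\eta_0$ and $\zeta=E+\I\eta_*$,
\[
G^\theta(z)-G^\theta(\zeta)=G^\theta(\zeta)\big[(z-\zeta)+(z-\zeta)^2G^\theta(z)\big]G^\theta(\zeta).
\]
The bracket has norm $\lesssim\eta_*^2/\eta_0$. By \eqref{born}, its contribution to $\|\Gamma\|_\HS$ is $\lesssim(\eta_*^2/\eta_0)\|P\|_\HS\prec n^8$.
\end{proof}

By Lemma \ref{l:count} and \eqref{lltheta}, w.o.p.\ $H^\theta$ has $(1+o(1))\fn/N$ eigenvalues in $J$. The same holds if the endpoints of $J$ are moved by $O(\ell)$.

\section{Relaxation by a GOE perturbation}\label{s:goe}

In this section $\mu_i,u_i$ belong to $H^0$, and we consider only indices with $\mu_i\in I$. The scalar part of the perturbation is $\prec\sqrt n/N$ and affects none of the estimates for $H'$, so we absorb it into $H'$. We condition on $H'$, on the event where Proposition \ref{p:local} holds. In the basis $(u'_b)$ we then have $H^0=\diag(\mu'_b)+\sqrt\sigma W$, and we write $c_{ib}=\langle u'_b,u_i\rangle$.

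\subsection{Eigenvector coefficients}
We use the following result of Bourgade, Huang and Yau \cite[Theorem 2.1 and Proposition 2.2]{BHY}. Suppose $\|H'\|\lesssim1$ and $\Im\langle G'(z)\rangle\asymp1$ for $\Re z$ near $I$ and $\sqrt n/N\le\Im z\le1$. Then for small $\kappa>0$, w.o.p., for all $z$ with $\Re z\in I$ and $\Im z=N^{-1+\kappa}$,
\[
|\langle u'_b,G^0(z)u'_b\rangle-g_b|\le\Im g_b,\qquad g_b=(\mu'_b-z-\sigma m_{\rm fc}(z))^{-1},
\]
where $\Im m_{\rm fc}\asymp1$ and $|m_{\rm fc}|\lesssim\log N$. Taking $\Re z=\mu_i$ gives
\begin{equation}\label{lorentz}
c_{ib}^2\prec\frac{\sigma/N}{(\mu'_b-\mu_i)^2+\sigma^2}.
\end{equation}
Set $\alpha_{ixb}=\sqrt N c_{ib}u'_b(x)$ and $\cW_E=\{b:|\mu'_b-E|\le n^{1.1}/N\}$. The local law for $H'$ gives $|\cW_E|\lesssim n^{1.1}$. With \eqref{lorentz} it also gives, for $|\mu_i-E|\le\sigma$,
\begin{equation}\label{coeff}
\max_b\alpha_{ixb}^2\prec n^{-1},\qquad\sum_b\alpha_{ixb}^2\prec1,\qquad\sum_{b\notin\cW_E}\big(\alpha_{ixb}^2+c_{ib}^2\big)\prec n^{-0.1}.
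\end{equation}
For the first bound we used $Nu'_b(x)^2\prec1$ when $\mu'_b$ is near $I$, and $u'_b(x)^2\le1$ otherwise.

\begin{lem}\label{l:cov}
W.o.p., for all $i,j,x,y$,
\[
\sum_b\alpha_{ixb}\alpha_{jyb}=\delta_{ij}r_{\mu_i}(x-y)+O(n^{-1/50}).
\]
\end{lem}

\begin{proof}
Fix $x,y$ and a point $E$ of a grid of spacing $\sigma$, and consider $i$ with $|\mu_i-E|\le\sigma$. By \eqref{coeff}, the terms $b\notin\cW_E$ contribute $\prec n^{-1/20}$. Split $\cW_E$ into blocks by energy intervals of length $\asymp n^{0.1}/N$. Apply Lemma \ref{l:count} to $H'$ with $\eta=n^{0.05}/N$. It shows that each block has $\asymp n^{0.1}$ elements, and that the average of $Nu'_b(x)u'_b(y)$ over a block is $r_E(x-y)$ up to an error $\prec n^{-1/40}$.

Let $d_b$ be $Nu'_b(x)u'_b(y)$ minus its block average, so $d_b\prec1$. Since the vectors $(c_{ib})_b$ are orthonormal, it remains to bound $\sum_{b\in\cW_E}c_{ib}c_{jb}d_b$. Let $\mathcal E_d$ be the event that this sum exceeds $n^{-0.1}$ in modulus for some $j$ and some $i$ with $\max_{b\in\cW_E}c_{ib}^2\le n^{-0.9}$. By \eqref{lorentz}, it suffices to show that $\mathcal E_d$ is negligible.

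Let $\pi$ permute each block uniformly and independently. For fixed $c_i,c_j$, the sum $\sum c_{ib}c_{jb}d_{\pi(b)}$ consists of independent centered block terms. The term of a block $B$ is at most $\|d\|_\infty\|c_i\one_B\|\|c_j\one_B\|$, and the squares of these bounds sum to at most $n^{-0.75}$. By Hoeffding's inequality and Fubini's theorem, some $\pi$ satisfies $\P(\mathcal E_{d\circ\pi})\le2N^2\exp(-cn^{0.55})$.

Conjugating by $\pi$ shows that $\P(\mathcal E_d)$ is the probability of $\mathcal E_{d\circ\pi}$ for the matrix $\diag(\mu'_{\pi(b)})+\sqrt\sigma W$. Its likelihood ratio with respect to $\diag(\mu'_b)+\sqrt\sigma W$ has second moment
\[
\exp\Big(\frac N{2\sigma}\sum_b(\mu'_b-\mu'_{\pi(b)})^2\Big)\le\exp(Cn^{0.3}).
\]
The Cauchy--Schwarz inequality gives $\P(\mathcal E_d)\le\exp(-c'n^{0.55})$.
\end{proof}

Call $\mu_i$ \emph{isolated} if no other eigenvalue lies within $2\ell$ of it.

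\begin{lem}\label{l:crowd}
For each $D$ there is $k_0$ such that, with probability at least $1-N^{-D}$, no interval of length $4\ell$ in $I$ contains more than $k_0$ eigenvalues. With probability $1-o(1)$, at most $n^{-1/2}\fn/N$ eigenvalues within $\ell$ of $J$ fail to be isolated.
\end{lem}

\begin{proof}
We use the generalized Minami estimate \cite{BHS,GV}. Suppose i.i.d.\ variables with density at most $\rho_\infty$ are added to the diagonal of a fixed Hermitian matrix. Then each principal $k\times k$ minor of $\Im G(z)$ has expectation at most $(\pi\rho_\infty)^k$. We apply this to the diagonal of $\sqrt\sigma W$, with $\rho_\infty\le N/\sqrt n$.

Suppose $k$ eigenvalues lie within $4\ell$ of $E$. On the event \eqref{coeff}, the compression of $\Im G^0(E+\I\ell)$ to $\cW_E$ has $k$ eigenvalues $\gtrsim1/\ell$. Its principal $k\times k$ minors then sum to $\gtrsim_k\ell^{-k}$. By Markov's inequality, this has probability $\lesssim_k(n^{1.1}\ell N/\sqrt n)^k\le n^{-2k}$.

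A union bound with $k$ large gives the first claim. Take $k=2$ and cover $J$ by $O(|J|/\ell)$ overlapping intervals. Off a negligible event, the expected number of non-isolated eigenvalues is then $\lesssim k_0|J|\ell^{-1}n^{-4}\lesssim\fn/(Nn)$. This gives the second claim.
\end{proof}

\subsection{Extreme entries}
Let $(\epsilon_b)$ be independent uniform signs. Conjugating $H^0$ by $\diag(\epsilon_b)$ in the basis $(u'_b)$ preserves its law and its eigenvalues. We may therefore realize the rescaled entries $\xi_{ix}=\sqrt Nu_i(x)$ as
\[
\xi_{ix}=\sum_b\alpha_{ixb}\epsilon_b .
\]
Let $\P_\epsilon$ be probability over the signs only. We work on the event where \eqref{coeff} and Lemma \ref{l:cov} hold.

\begin{prop}\label{p:signs}
\begin{enumerate}
\item If $|\mathcal C|\le k_0$ and $t\lesssim\log N$, then $\P_\epsilon(\sum_{i\in\mathcal C}\xi_{ix}^2>t)\lesssim(\log N)^{k_0}e^{-t/2}$.
\item If $\mathcal I$ is an index set, not depending on the signs, with $N|\mathcal I|=(1+o(1))\fn$, then
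\[
\P_\epsilon\Big(\max_{i\in\mathcal I,\,x}\xi_{ix}^2\le t_y\Big)\to\exp(-e^{-y}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\xi=(\xi_{ix})_{i\in\mathcal C}$, let $g$ be an independent standard Gaussian vector, and let $s=1-1/\log N$. By $\cosh u\le e^{u^2/2}$ and Lemma \ref{l:cov},
\[
\E e^{s|\xi|^2/2}=\E e^{\sqrt s\,g\cdot\xi}\le\E e^{s(1+O(n^{-1/50}))|g|^2/2}\lesssim(\log N)^{k_0}.
\]
Now apply Markov's inequality.

(2) We first replace the signs by Gaussians $g_b$, using the Slepian--Stein interpolation of \cite{CCK}. Let $\xi_p(w)=\pm\sum_b\alpha_{ixb}w_b$ for $p=(i,x,\pm)$, and let $\beta=n^{1/10}$. Set
\[
h(w)=f\Big(\beta^{-1}\log\sum_pe^{\beta\xi_p(w)}\Big),
\]
where $f$ is a smooth step function of width $1/\log N$. The argument of $f$ is within $O(\log N/\beta)$ of the maximum. With Gibbs weights $\pi_p\propto e^{\beta\xi_p}$, we have $|\partial_b^3h|\prec\beta^2\sum_p\pi_p|\alpha_{pb}|^3$. Changing one coordinate of $w$ by $O(\log N)$ changes the weights by a bounded factor.

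Along $w=\sqrt u\,\epsilon+\sqrt{1-u}\,g$,
\[
\frac{\dd}{\dd u}\E h(w)=\frac12\sum_b\E\Big[\partial_bh(w)\Big(\frac{\epsilon_b}{\sqrt u}-\frac{g_b}{\sqrt{1-u}}\Big)\Big].
\]
Expand $\partial_bh$ in $w_b$ around zero. The terms of orders zero and one have mean zero. After summing over $b$ and integrating in $u$, the remainders are $\prec\beta^2\max_p\sum_b|\alpha_{pb}|^3\prec n^{-0.3}$.

So we may assume that the field is Gaussian, with covariance given by Lemma \ref{l:cov}. Normalizing its variances moves the threshold by $o(1)$. Its correlations $\rho_{pq}$ are at most $1-c$ in modulus. The normal comparison lemma \cite[Theorem 11.1.2]{LLR} says that the distribution function of the maximal square at $t_y$ differs from that of independent variables by at most
\[
C\sum_{p\ne q}|\rho_{pq}|\exp\Big(-\frac{t_y}{1+|\rho_{pq}|}\Big).
\]
Here $e^{-t_y}\asymp\fn^{-2}\log\fn$. Pairs with $i=j$ and $|x-y|\le N^\kappa$ contribute $\lesssim\fn N^{d\kappa}\fn^{-1-c}$, which is $o(1)$ for small $\kappa$. All other pairs have $|\rho_{pq}|\le N^{-c}$ by Lemma \ref{l:free}, and contribute $\lesssim N^{-c}\log N$. Finally, $\fn\,\P(g^2>t_y)\to e^{-y}$.
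\end{proof}

\section{Eigenvector regularization}\label{s:reg}

Let $\mathcal G^+$ be a grid in $J$ of spacing $\asymp\eta_0/n$. Let $\mathcal G^-$ consist of its points at distance at least $\ell$ from $J^c$. For a symmetric matrix with resolvent $G$, put $w_i(E)=\eta_0^2/((\mu_i-E)^2+\eta_0^2)$ and
\[
S^+_{xE}=N\eta_0\Im G_{xx}(E+\I\eta_0)=\sum_iw_i(E)\xi_{ix}^2,\qquad\Omega_E=\frac1N\sum_xS^+_{xE}=\sum_iw_i(E),\qquad S^-_{xE}=\frac{S^+_{xE}}{\Omega_E+1/n}.
\]
The regularized maxima are
\[
\cS^\pm=\frac1n\log\sum_{x,\,E\in\mathcal G^\pm}\exp(nS^\pm_{xE})=\max_{x,\,E\in\mathcal G^\pm}S^\pm_{xE}+O\Big(\frac{\log N}n\Big).
\]
For every $H^\theta$, \eqref{lltheta} gives w.o.p.
\begin{equation}\label{far}
\sum_{|\mu_i-E|>\ell}w_i(E)\xi_{ix}^2\lesssim\frac{N\eta_0^2\eta_*}{\ell^2}\Im G^\theta_{xx}(E+\I\eta_*)\lesssim n^{-2}.
\end{equation}
Averaging over $x$ gives the same bound for $\sum_{|\mu_i-E|>\ell}w_i(E)$. Each eigenvalue in $J$ has weight $1-O(n^{-2})$ at the nearest grid point. Hence w.o.p.
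\begin{equation}\label{sandwich}
\cS^--o(1)\le\cM_J\le(1+O(n^{-2}))\,\cS^+ .
\end{equation}
The normalization in $S^-$ makes the first inequality valid even when eigenvalues cluster.

\begin{lem}\label{l:reg}
For $H^0$, every $D$ and $t\lesssim\log N$, we have $\P(\cS^+>t)\le(\log N)^C\fn e^{-t/2}+N^{-D}$. Moreover,
\[
\liminf_{L\to\infty}\P(\cS^+\le t_y)\ge\exp(-e^{-y})\ge\limsup_{L\to\infty}\P(\cS^-\le t_y).
\]
\end{lem}

\begin{proof}
Let $\mathcal C_E=\{i:|\mu_i-E|\le\ell\}$. By \eqref{far}, $S^+_{xE}\le\sum_{i\in\mathcal C_E}\xi_{ix}^2+o(1)$. On the event of Lemma \ref{l:crowd}, each $\mathcal C_E$ consists of at most $k_0$ consecutive indices, so there are $O(\fn/N)$ distinct such sets. The tail bound follows from Proposition \ref{p:signs}(1).

With probability $1-o(1)$, only $O(n^{-1/2}\fn/N)$ of these sets contain a non-isolated index. By the same bound, with probability $1-o(1)$ none of them gives a sum above $t_y-1$. The remaining nonempty sets are isolated singletons, and Proposition \ref{p:signs}(2) gives the claim for $\cS^+$.

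Suppose $\mu_i\in J$ is isolated and at distance at least $2\ell$ from $J^c$, and let $E$ be the nearest grid point. Then $\Omega_E=1+O(n^{-2})$, so $S^-_{xE}\ge(1-O(1/n))\xi_{ix}^2$. Apply Proposition \ref{p:signs}(2) to these indices.
\end{proof}

\section{Proofs of main results}\label{s:main}

\begin{lem}\label{l:compare}
Let $f$ have two bounded continuous derivatives. For every $D$ and large $L$,
\[
\Big|\frac{\dd}{\dd\theta}\E f(\cS^\pm(H^\theta))\Big|\le N^{-a/2}\,\E\big[(|f'|+|f''|)(\cS^\pm(H^\theta))\big]+N^{-D}(\|f'\|_\infty+\|f''\|_\infty).
\]
\end{lem}

\begin{proof}
By Gaussian integration by parts, the derivative is $\sigma/2$ times the expected contraction of $\cT$ with the Hessian of $f(\cS^\pm)$. In a symmetric direction $Q$, with $\psi=Ge_x$,
\[
\partial_QG_{xx}=-\psi^{\mathsf T}Q\psi,\qquad\partial_Q^2G_{xx}=2\psi^{\mathsf T}QGQ\psi .
\]
The Gibbs weights in $\cS^\pm$ sum to one, and $\Omega_E$ is an average over $x$. Also $S^+_{xE}\prec n^C$ by \eqref{rep}. By the chain rule, the contraction is therefore a linear combination, with total weight $\prec n^C(|f'|+|f''|)$, of terms
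\[
\cT(\psi,\psi,\psi',\psi')\qquad\text{and}\qquad\psi^{\mathsf T}F(G)\psi .
\]
Here $G=G^\theta(E+\I\eta_0)$, $\psi=Ge_x$ and $\psi'=G^\theta(E'+\I\eta_0)e_y$, up to complex conjugation. In this proof $C$ is absolute.

By \eqref{rep}, $\psi=P_E^{1/2}h$ and $\psi'=P_{E'}^{1/2}h'$ with $\|h\|,\|h'\|\prec n^8$. The first term is thus $\prec n^C\fa$, where $\fa=\fa(\lambda^2-\sigma,\eta_*)$. In the second term, insert \eqref{rep} for $G$. The part $G'(E+\I\eta_*)$ is controlled by the second quantity in \eqref{vertices}. The part $P^{1/2}\Gamma P^{1/2}$ is controlled by the first, since $\|\Gamma\|_\HS\prec n^8$.

By Proposition \ref{p:wick}, the total is $\prec\sigma n^CN^{1-a}(|f'|+|f''|)$. Since $a$ does not depend on $\delta$, we may choose $\delta$ so that $n^{C+1}\le N^{a/4}$. On the exceptional event all terms are bounded by a power of $N$.
\end{proof}

\subsection{Proof of Theorem \ref{t:tail}}
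By monotonicity it suffices to consider $t\le(2D+10)\log N$. Choose smooth $f_j$ with $\one_{[t-j,\infty)}\le f_j\le\one_{[t-j-1,\infty)}$ and $|f_j'|+|f_j''|\lesssim f_{j+1}$. Put $p_j=\sup_\theta\E f_j(\cS^+(H^\theta))$. Lemmas \ref{l:reg} and \ref{l:compare} give, for bounded $j$,
\[
p_j\lesssim(\log N)^C\fn e^{-t/2}+N^{-a/2}p_{j+1}+N^{-D-1}.
\]
Iterate $\lceil2(D+1)/a\rceil$ times and use $p_j\le1$. By \eqref{sandwich}, $\P(\cM_J>t+1)\le p_0+N^{-D-1}$, which proves the tail bound. The last statement follows because $\fn\le N^2$. \qed

\subsection{Proof of Theorem \ref{t:gumbel}}
Apply Lemma \ref{l:compare} to smooth step functions of fixed small width near $t_y$, and then let the width tend to zero. This shows that the two limit inequalities of Lemma \ref{l:reg} also hold for $H^1$. Since $H^1$ has the law of $H$, the theorem follows from \eqref{sandwich}. \qed

\subsection{Proof of Corollary \ref{c:const}}
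For $J=I$ we have $\fn\asymp N^2$, so the first claim follows from Theorem \ref{t:gumbel}. For the second, decrease $\eps$ so that $\eps<\kappa/4$, and take $J=[E-N^{-1+\eps},E+N^{-1+\eps}]$. This interval contains an eigenvalue w.o.p., and $\fn\lesssim N^{1+\eps}$. Apply Theorem \ref{t:tail}. \qed

\appendix

\section{Resolvent estimates}\label{a:local}

\subsection{The flow}
Fix $w$ with $\Re w\in I$ and $\lambda^2\lesssim\gamma:=\Im w\lesssim\lambda$. Let $M=(A-w)^{-1}$ and $m=M_{00}$. We consider $G=(H(v)-z(v))^{-1}$ along the characteristic $z(v)=w-vm$. Put
\[
\tau=\frac{\Im z}{\Im m}=\tau_0-v,\qquad s=\log\frac{\tau_0}\tau ,
\]
so that $\tau_0\asymp\gamma$. We run the flow while $\tau\gtrsim N^{-1+\delta}$; thus $s\lesssim\log N$. With $g=\diag G-m$, It\^o's formula gives
\begin{equation}\label{flow}
\dd G=-\sqrt\tau\sum_kGe_ke_k^{\mathsf T}G\,\dd\beta_k+\tau GgG\,\dd s,\qquad G|_{s=0}=M,
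\end{equation}
where the $\beta_k$ are standard Brownian motions in the time $s$. Define
\[
\Lambda=\max_{x,y}|G_{xy}-M_{xy}|,\qquad\Phi=\tau\max_x\sum_y|G_{xy}|^4,\qquad Y=\tau\,G\circ\bar G,\qquad X=\diag(Y\one)-Y .
\]
Thus $X$ is the Laplacian with conductances $Y_{xy}$, and $\langle f,Xf\rangle=\frac\tau2\|[G,f]\|_\HS^2$. Let $\cR=X^{-1}$ on $\one^\perp$. Its initial value $\cR_0$ is a Fourier multiplier. By $\|X_0\|\le2$ and Lemma \ref{l:free}(3),
\begin{equation}\label{R0}
\tfrac12\le\cR_0(q)\lesssim1+\gamma^2/|q|^2 .
\end{equation}
Set $\cR^*=1+e^{-s}(\cR_0-1)$ and $\Psi=\gamma^{c_1}+1/(N\tau)$, where $c_1\le1$ is the exponent in Lemma \ref{l:free}(2). The parameter $\Psi$ increases with $s$ and is at most a negative power of $N$.

\begin{prop}\label{p:flow}
Uniformly along the flow,
\[
\Lambda\prec\Psi^{1/2},\qquad\Phi\prec\Psi,\qquad\Theta:=\|(\cR^*)^{-1/2}\cR(\cR^*)^{-1/2}-1\|\prec\Psi^{1/4}.
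\]
\end{prop}

Let $\Phi_x=\tau\sum_y|G_{xy}-M_{xy}|^4$, and fix a small $\kappa>0$. Let $T$ be the first time at which $\Lambda=N^\kappa\Psi^{1/2}$, or $\max_x\Phi_x=N^\kappa\Psi$, or $\Theta=1/100$. Before $T$ we have $\|G\|\lesssim1/\tau$ and $\Phi\lesssim N^\kappa\Psi$, and the Ward identity gives $Y\one=1+O(\Lambda)$. Hence $\|Gh\|_\infty\lesssim\tau^{-1/2}\|h\|$ for every vector $h$, and
\begin{equation}\label{holder}
\sum_k|G_{xk}|^2|(Gh)_k|^2\le(\Phi/\tau)^{1/2}\|Gh\|_2\|Gh\|_\infty\lesssim\Phi^{1/2}\tau^{-2}\|h\|^2 .
\end{equation}
Since $\Psi$ changes by a bounded factor in unit time, we apply Lemma \ref{l:mart} on the intervals $[0,j\wedge T]$, $j\in\mathbb N$.

Let $\widetilde G$ be the resolvent along a second characteristic with the same $\tau_0$, or its complex conjugate. When it is present, $T$, $\Lambda$ and $\Phi$ refer to both characteristics. Put $Z=\tau G\circ\widetilde G$. This matrix is complex symmetric, and $\|Z\|\le2$ by the Schur test. Expanding the square gives
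\begin{equation}\label{connection}
\tfrac\tau2\big\|Gf-f\overline{\widetilde G}\big\|_\HS^2=(1+O(\Lambda))\|f\|^2-\langle f,(\Re Z)f\rangle .
\end{equation}

\begin{lem}\label{l:Z}
Suppose $\Re Z\le1-c'$ w.o.p.\ at a deterministic time $s_1$, for a constant $c'\in(0,1)$. Then w.o.p.\ $\|Z_s\|\le Ce^{-(s-s_1)/2}+N^{-c}$ for $s_1\le s\le T$, where $c=c(\delta)>0$. If $\widetilde G$ is not conjugated, the hypothesis holds with $s_1=0$.
\end{lem}

\begin{proof}
By \eqref{flow}, the drift of $Z$ is $-Z+Z^2+\tau^2(GgG)\circ\widetilde G+\tau^2G\circ(\widetilde G\widetilde g\widetilde G)$. The last two terms have norm $O(\Lambda)$ by the Schur test. The martingale coefficients are $-\tau^{3/2}\diag(Ge_k)\widetilde G\diag(Ge_k)$, plus the same term with $G$ and $\widetilde G$ exchanged. By \eqref{holder} with $h=f\widetilde Ge_x$,
\[
\tau^3\sum_k\|\diag(Ge_k)\widetilde G\diag(Ge_k)f\|^2=\tau^3\sum_{x,k}|G_{xk}|^2|(\widetilde GfG)_{xk}|^2\lesssim\Phi^{1/2}\|f\|^2 .
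\]
By Lemma \ref{l:mart}, after subtracting a process of norm at most $N^{-c}$, the matrix $Z$ solves $Z'=-Z+Z^2+O(N^{-c})$.

The exact solution started from $Z_{s_1}$ is $e^{-u}Z_{s_1}(1-(1-e^{-u})Z_{s_1})^{-1}$, where $u=s-s_1$. The inverted matrix has Hermitian part at least $c'$, so this solution has norm at most $2e^{-u}/c'$. By Gr\"onwall's inequality, $\|Z\|\le1/4$ after a bounded time. From then on the equation contracts at rate at least $1/2$.

For the last claim, evaluate \eqref{connection} at $s=0$ on plane waves. The multipliers of $M$ and $\overline{\widetilde M}$ have imaginary parts of opposite signs. So $1-\Re Z_0\ge\frac{\tau_0}{2N}\sum_p(\Im(e(p)-w)^{-1})^2\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flow}]
We improve each of the three bounds defining $T$.

\emph{The entries.} The martingale part of $G_{xy}$ has quadratic variation at most $\int\Phi\,\dd s$, so it is $\prec(N^\kappa\Psi)^{1/2}$. The drift of $g$ is $Zg$, with $Z=\tau G\circ G$. We have $\|Z\|_{\infty\to\infty}\le2$. By Lemma \ref{l:Z} and the Riesz--Thorin theorem, $\|Z\|_{p\to p}\lesssim e^{-s/p}+N^{-2c/p}$. For fixed $p$ this has a bounded time integral. Gr\"onwall's inequality in $\ell^p$ gives $\|g\|_\infty\prec N^{1/p}(N^\kappa\Psi)^{1/2}$ for every $p$. Since $\tau|(GgG)_{xy}|\lesssim\|g\|_\infty$, we obtain $\Lambda\prec N^{\kappa/2}\Psi^{1/2}$.

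\emph{The inverse Laplacian.} By \eqref{flow}, the drift of $Y$ is $-Y+Y^2+2\tau^2\Re(\bar G\circ GgG)$. For real $f$,
\[
\tfrac12\sum_{x,y}(Y^2)_{xy}(f_x-f_y)^2=\sum_k(Y\one)_k\sum_xY_{xk}(f_x-f_k)^2-\|Xf\|^2=(2+O(\Lambda))\langle f,Xf\rangle-\|Xf\|^2 .
\]
The term containing $g$ contributes $O(\Lambda)\langle f,Xf\rangle$, because $[GgG,f]=[G,f]gG+Gg[G,f]$. Thus
\[
\dd X=(X-X^2+\mathcal E)\,\dd s+\sum_kX_k\,\dd\beta_k,\qquad\pm\mathcal E\lesssim\Lambda X .
\]
Here $(X_kf)(x)=-2\tau^{3/2}\Re\big(G_{xk}(\bar QG)_{xk}\big)$, where $Q=[f,G]$ and $\|Q\|_\HS^2=2\langle f,Xf\rangle/\tau$. Applying \eqref{holder} to the rows of $\bar Q$, and separately the Cauchy--Schwarz inequality in $x$, gives
\[
\sum_k\|X_kf\|_2^2\lesssim\Phi^{1/2}\langle f,Xf\rangle,\qquad\sum_k\|X_kf\|_1^2\lesssim\tau^{-1}\langle f,Xf\rangle .
\]
For $d\ge2$ we have $N^{-1}\sum_{q\neq0}|q|^{-2}\lesssim\log L$. So \eqref{R0} yields $\langle h,\cR h\rangle\lesssim\|h\|_2^2+\tau\gamma\log L\,\|h\|_1^2$ for $h\perp\one$. Therefore
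\begin{equation}\label{XRX}
\sum_kX_k\cR X_k\lesssim\vartheta^2X,\qquad\vartheta^2=(N^\kappa\Psi)^{1/2}+\gamma\log L .
\end{equation}
It\^o's formula now gives
\[
\dd\big(e^s(\cR-1)\big)=e^s\mathcal E'\,\dd s-e^s\sum_k\cR X_k\cR\,\dd\beta_k,\qquad\pm\mathcal E'\lesssim(\Lambda+\vartheta^2)\cR .
\]
The matrix $\mathcal N_s=e^s\cR_s^*=e^s-1+\cR_0$ increases in $s$ and changes by a bounded factor in unit time. For $s\le j\wedge T$ we have $e^s\cR\le2\mathcal N_j$, and hence $e^s\cR\mathcal N_j^{-1}\cR\le2\cR$. With \eqref{XRX}, this gives
\[
\sum_k\big(e^s\mathcal N_j^{-1/2}\cR X_k\cR\,\mathcal N_j^{-1/2}\big)^2\lesssim\vartheta^2 .
\]
Since $e^s(\cR^*-1)$ is constant in $s$, Lemma \ref{l:mart} gives $\Theta\prec\Lambda+\vartheta\prec N^{\kappa}\Psi^{1/4}$.

\emph{The fourth moment.} Fix $x$, and let $U_y=G_{xy}-M_{xy}$, $\varphi_y=|U_y|^2$ and $\chi_y=|G_{xy}|^2$. By It\^o's formula and H\"older's inequality, the drift of $\Phi_x$ is at most
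\[
-\Phi_x+6\tau\langle\varphi,Y\chi\rangle+4\Phi_x^{3/4}\,\tau^{1/4}\|\tau GgGe_x\|_4 .
\]
The vector $\tau GgGe_x$ has $\ell^\infty$ norm $O(\Lambda)$ and $\ell^2$ norm $O(\Lambda\tau^{-1/2})$. The last term is therefore $O(\Lambda\Phi_x^{3/4})$. We have $\|\chi-\varphi\|_2\le\|Me_x\|_4^2+2\|Me_x\|_4\|U\|_4$. By Young's inequality, replacing $\chi$ by $\varphi$ costs at most $\Phi_x/10+C\gamma^{c_1}$.

Since $\Theta\le1/100$, we have $Y\le1/20+2\Pi$, where $\Pi$ projects on $q=0$ and the frequencies with $\cR_0(q)>e^s/100$. By \eqref{R0}, once $s$ exceeds a constant $s_0$ these satisfy $|q|\lesssim\gamma e^{-s/2}$. Their number is then $\lesssim1+N\gamma\tau$, since $d\ge2$. Using $\|\varphi\|_1\lesssim1/\tau$, we find for $s\ge s_0$
\[
6\tau\langle\varphi,Y\varphi\rangle\le\tfrac3{10}\Phi_x+C\big(\gamma+1/(N\tau)\big).
\]
For $s\le s_0$ we use $\|Y\|\le2$. In all, the drift is at most $C(\one_{s\le s_0}\Phi_x+\Psi+\Lambda\Phi_x^{3/4})$.

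By \eqref{holder} with $h=|U|^2\bar U$, the quadratic variation of $\Phi_x$ grows at rate $\lesssim\Phi^{1/2}\Lambda^2\Phi_x$. Hence $\Phi_x\prec\Psi+N^{2\kappa}\Psi^{5/4}\lesssim\Psi$ for small $\kappa$.

Thus w.o.p.\ $T$ is never reached. Since $\kappa$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
Suppose $\Im z\le\lambda$. By Lemma \ref{l:free}, the map $w\mapsto z+vM_{00}(w)$ sends the convex compact set $\{|w-z|\le C\lambda^2,\ \Im(w-z)\ge c\lambda^2\}$ to itself. At a fixed point, the characteristic from $w$ reaches $z$ at time $v$. Now use Proposition \ref{p:flow} and $M_{xy}=R_{x-y}(z)+O(\lambda^c)$.

Suppose $\Im z\ge\lambda$. Use \eqref{born} with $A$ as the unperturbed matrix and $P=|A-z|^{-1}$. Here $P_{xx}\lesssim\log N$, and Lemma \ref{l:mart} gives $\|P^{1/2}B(v)P^{1/2}\|\prec(\lambda^2/\Im z)^{1/2}\le\lambda^{1/2}$.
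\end{proof}

\subsection{A two-resolvent bound}

\begin{prop}\label{p:two}
Let $a\le\eps/(2d)$ and $0<\delta<a$. There is $c=c(\delta)>0$ such that the following holds w.o.p. For $v\in[\lambda^2/2,\lambda^2]$, $N^{-1+\delta}\lesssim\nu\lesssim N^{-1+a}$, $E,E'\in I$ and all $f\perp\one$,
\[
\|P_E^{1/2}fP_{E'}^{1/2}\|_\HS^2\le N^{-c}\nu^{-1}\|f\|^2 .
\]
\end{prop}

\begin{proof}
We may take $f$ real. Let
\[
\mathcal Q(y,y')=\tr f\Im G(E+\I y)f\Im G(E'+\I y')=\big\langle f,\big(\Im G(E+\I y)\circ\Im G(E'+\I y')\big)f\big\rangle .
\]
The left side of the claim is a sum of $O(\log^2N)$ such terms with $y,y'\ge\nu$. The Schur test gives $\mathcal Q(y,y')\lesssim(yy')^{-1/2}\|f\|^2$. Monotonicity gives $\mathcal Q(y,y')\le yy'\nu^{-2}\mathcal Q(\nu,\nu)$. Use the first bound if $\max(y,y')\ge N^{c'}\nu$, with $c'$ small, and the second otherwise. It then suffices to prove $\mathcal Q\le N^{-c}\nu^{-1}\|f\|^2$ for one pair of heights comparable to $\nu$.

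By the fixed point argument above, choose $w$ with $w=E+\I\nu\Im M_{00}(w)+vM_{00}(w)$, and similarly $w'$ for $E'$. The two characteristics have the same $\tau_0=\nu+v\asymp\lambda^2$, and they end at $\tau=\nu$. Call their resolvents $G_1$ and $G_2$. Then
\[
\Im G_1\circ\Im G_2=\tfrac12\Re(G_1\circ\bar G_2)-\tfrac12\Re(G_1\circ G_2),
\]
and Lemma \ref{l:Z} handles the second term. It remains to bound $\langle f,\Re(\tau G_1\circ\bar G_2)f\rangle$ from above.

If $E=E'$, this is $\langle f,Yf\rangle$. By Proposition \ref{p:flow} and \eqref{R0}, it is at most $N^{-c}\|f\|^2$, because $e^{-s}\max_q\cR_0(q)\lesssim\nu\lambda^2L^2\lesssim N^aL^{-2\eps}$. Let $\omega=|E-E'|$. The inequality $\Im G(E'+\I\nu)\lesssim(1+\omega^2/\nu^2)\Im G(E+\I\nu)$ extends the bound on $\mathcal Q$ to $\omega\le N^{c'}\nu$.

For larger $\omega$ we verify the hypothesis of Lemma \ref{l:Z} for $Z=\tau G_1\circ\bar G_2$. Let $K$ be a large constant. If $K\omega\ge\tau_0$, then $|\Re(w-w')|\gtrsim\gamma$ by Lemma \ref{l:free}(1). The hypothesis holds at $s_1=0$ by \eqref{connection} and Lemma \ref{l:free}(3).

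Otherwise let $s_1$ be the time at which $\tau=K\omega$. Now $|M_{00}(w)-M_{00}(w')|=o(1)$. So at time $s_1$ we have $|z_1-z_2|=(1+o(1))\omega$, and the two heights equal $(1+o(1))\eta$ with $\eta\asymp\tau$. For any real $h$, put $O=G_1h-hG_2$ and $U=G_1-G_2=(z_1-z_2)G_1G_2$. Then
\[
O+O^{\mathsf T}=Uh+hU,\qquad O-O^{\mathsf T}=[G_1+G_2,h].
\]
The Leibniz rule gives
\[
\|[U,h]\|_\HS\lesssim K^{-1}\big(\|[G_1,h]\|_\HS+\|[G_2,h]\|_\HS\big)\lesssim K^{-1}\big(\|O\|_\HS+\|[U,h]\|_\HS\big).
\]
For large $K$ it follows that $\|[U,h]\|_\HS\le\|O\|_\HS$, and so $\|Uh\|_\HS\lesssim\|O\|_\HS$. The resolvent identity and Proposition \ref{p:flow} give
\[
\|Ue_x\|^2=\frac{2\Im m}\eta\Big(\frac{\omega^2}{\omega^2+4\eta^2}+o(1)\Big)\gtrsim\frac1{K^2\tau}.
\]
By \eqref{connection}, $1-\Re Z\gtrsim K^{-2}$ at time $s_1$.

In both cases Lemma \ref{l:Z} gives $\|Z\|\le N^{-c}$ at the final time.
\end{proof}

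\section{The Wick rule}\label{a:wick}

We prove Proposition \ref{p:wick}. Take $a$ small in terms of $\eps$, $d$, $c_0$ and the exponents in Lemma \ref{l:free}. For $\nu\lesssim\nu_1$, the error in Proposition \ref{p:local} is then $\prec(N\nu)^{-1/2}$ for all propagators at scale $\nu$. Let $\epsilon=N^{-c}$, where $0<c\le\delta$ is small enough for Proposition \ref{p:two}. Let $\fa_4\le\fa$ be the supremum of the first quantity in \eqref{vertices}.

For $\alpha\in[0,1]$, let $(\mathrm H_\alpha)$ be the assertion
\[
\fa(v,\nu)\prec\nu_1^{-1}(\nu_1/\nu)^\alpha\qquad\text{for }\ \lambda^2-C\nu_1\le v\le\lambda^2,\quad N^{-1+\delta}/C\le\nu\le C\nu_1 .
\]
We require it for every constant $C$, with energies within $C\nu_1$ of $I$ and heights at most $C$. We prove $(\mathrm H_1)$, and then show that $(\mathrm H_\alpha)$ implies $(\mathrm H_{(\alpha-c/8)_+})$. After boundedly many steps this gives $(\mathrm H_0)$, which is the proposition.

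\paragraph{The initial bound.} For a propagator $S$, the local law gives $\|F(S)\|\prec(N\nu)^{-1/2}$. By \eqref{Pbounds}, the second quantity in \eqref{vertices} is $\prec1/\nu$. The third equals
\[
\sum_k(S_{kk}-\langle S\rangle)(S'_{kk}-\langle S'\rangle)-2\langle SS'\rangle\prec1/\nu .
\]
For the first, each pairing in $\cT$ contributes at most $N^{-1}\max_E\|P_E\|_\HS^2\prec1/\nu$. The diagonal part has squared norm at most $\max_E\sum_{x,y}(P_E)_{xy}^4$. For $|x-y|>N^{1/(2d)}$ we have $|S_{xy}|^2\prec1/(N\nu)$, by the local law and the decay of $R$. The Ward identity then gives
\[
\sum_y|S_{xy}|^4\prec N^{1/2}+\frac1{N\nu^2}\lesssim\frac1{N\nu^2}.
\]
This proves $(\mathrm H_1)$.

\paragraph{Diagrams.} A \emph{diagram} $\mathcal K(S_1,\dots,S_4)$ is a full contraction of $\cT\otimes\cT$ in which the eight indices are paired by four propagators. Each line either joins the two copies of $\cT$, and is called \emph{open}, or forms a loop at one copy.

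Factor the open lines as $P^{1/2}\Gamma P^{1/2}$. The Cauchy--Schwarz inequality then gives $|\mathcal K|\lesssim\fa^2$. Conversely, the square of each quantity in \eqref{vertices} is a linear combination of diagrams of total weight $O(\log^4N)$. For $\fa_4^2$ only diagrams with four open lines occur. So it is enough to estimate diagrams.

We need two facts. First, a product $SS'$ of propagators at scale $\nu$ is a superposition of propagators at scale $\nu/2$, with total weight $O(1/\nu)$. This follows from the resolvent identity if the spectral parameters are at least $\nu/4$ apart, and from Cauchy's formula otherwise. The resulting change of scale is absorbed by the constant $C$ in $(\mathrm H_\alpha)$, and we suppress it.

Second, for propagators $S,S'$ at energies $E,E'$ and any matrix $\Sigma$,
\begin{equation}\label{pinch}
\sum_k|(S\Sigma S')_{kk}|^2\lesssim\frac1N|\tr\Sigma S'S|^2+\frac\epsilon\nu\|P_E^{1/2}\Sigma P_{E'}^{1/2}\|_\HS^2 .
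\end{equation}
The first term is the component of the vector $((S\Sigma S')_{kk})_k$ along $\one$. The orthogonal component is bounded by pairing it with $f\perp\one$ and using Proposition \ref{p:two}.

\paragraph{Evolution of a diagram.} Fix a diagram at time $v$ and scale $\nu$, with spectral parameters $\zeta_j$. For $v'\in[v-\nu_1,v]$, evaluate it on $H(v')$ at the points $\zeta_j+(v-v')R_0(\zeta_j)$, conjugated where appropriate. These propagators are at a scale $\nu'\asymp\nu+v-v'$. They satisfy
\[
\dd S_j=-\sum_kS_je_ke_k^{\mathsf T}S_j\,\dd B_k+S_jg_jS_j\,\dd v',\qquad g_j=\diag S_j-R_0(\zeta_j).
\]
The local law and the H\"older continuity of $R_0$ give $\|g_j\|_2^2\prec1/\nu'$. At the initial time, $(\mathrm H_1)$ gives $\mathcal K\prec\nu_1^{-2}$. Below, $\fa$ and $\fa_4$ are evaluated at $(v',\nu')$.

Let $\mathcal K_{j,k}$ be the diagram with $S_j$ replaced by $S_je_ke_k^{\mathsf T}S_j$. Then $\mathcal K_{j,k}=(S_j\Sigma S_j)_{kk}$, where $\Sigma$ is obtained by cutting the line $j$. The matrix $P^{1/2}\Sigma P^{1/2}$ is a contraction of two tensors from \eqref{vertices}, so its Hilbert--Schmidt norm is $\lesssim\fa^2$. Also $|\tr\Sigma S_j^2|\lesssim\fa^2/\nu'$ by the first fact. Since $1/(N\nu')\lesssim\epsilon$, \eqref{pinch} gives
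\[
\sum_k|\mathcal K_{j,k}|^2\lesssim\frac{\epsilon\,\fa^4}{\nu'},\qquad\Big|\sum_k(g_j)_k\mathcal K_{j,k}\Big|\prec\frac{\epsilon^{1/2}\fa^2}{\nu'} .
\]
These control the quadratic variation and the drift from a single line.

The remaining drift consists of the It\^o cross terms. In each of them two lines $i\ne j$ are cut, and the four ends are attached through $S_i,S_i,S_j,S_j$ to the tensor $\sum_ke_k^{\otimes4}$. We bound them in two ways.

Suppose first that all four lines are open, and take $(i,j)=(1,2)$. The cross term is at most
\[
C\sum_k\big\|(P_{E_3}^{1/2}\otimes P_{E_4}^{1/2})\,\cT(S_1e_k,S_2e_k,\cdot,\cdot)\big\|^2 .
\]
Apply \eqref{pinch} to each coordinate and sum. The trace terms produce $P_{E_3}^{1/2}F(S_1S_2)P_{E_4}^{1/2}$, of norm $\lesssim\fa/\nu'$. The cross term is therefore $\lesssim\epsilon\fa^2/\nu'$.

For a general diagram, write $\sum_ke_k^{\otimes4}$ as $\cT$ plus the three pairings. Each pairing gives $1/N$ times a diagram in which two lines are products of two propagators. This is $\lesssim\fa^2/(N\nu'^2)\lesssim\epsilon\fa^2/\nu'$. The term $\cT$ gives a network of three tensors from \eqref{vertices}, and the new tensor carries no loop. By the Cauchy--Schwarz inequality it is $\lesssim\fa_4\fa^2$.

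\paragraph{Iteration.} Assume $(\mathrm H_\alpha)$, and note that $\int\dd v'/\nu'\lesssim\log N$. For diagrams with four open lines, the preceding bounds and Lemma \ref{l:mart} give
\[
\mathcal K\prec\nu_1^{-2}\big(1+\epsilon^{1/2}(\nu_1/\nu)^{2\alpha}\big).
\]
Since $\epsilon\lesssim(\nu/\nu_1)^c$, we obtain $\fa_4\prec\nu_1^{-1}(\nu_1/\nu)^{(\alpha-c/4)_+}$. In particular,
\[
\nu\,\fa_4(v,\nu)\prec(\nu/\nu_1)^{c/4}
\]
throughout the range of $(\mathrm H_\alpha)$. For a general diagram the drift is therefore $\prec(\nu'/\nu_1)^{c/4}\fa^2/\nu'$, and the bound on the quadratic variation is unchanged. Integrating,
\[
\mathcal K\prec\nu_1^{-2}(\nu_1/\nu)^{(2\alpha-c/4)_+}.
\]
This is $(\mathrm H_{(\alpha-c/8)_+})$, and the proof is complete. \qed

\section{Preliminary estimates}\label{a:free}

\begin{proof}[Proof of Lemma \ref{l:free}]
(1) For $E$ near $I$, the level set $\{e=E\}$ is a nonempty analytic hypersurface. It contains no open piece of a hyperplane. Indeed, $e$ can be constant on a hyperplane only if each term $\cos p_j$ is constant there or cancels against another term. A single linear relation achieves this only when $d=2$ and $E=0$.

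The surface is therefore of finite type, uniformly in $E$. By \cite[Chapter VIII, \S3.2]{Stein}, the function
\[
\varrho_x(E)=(2\pi)^{-d}\int_{e=E}e^{\I p\cdot x}|\nabla e|^{-1}\,\dd S
\]
is $O((1+|x|)^{-c})$. Its derivative in $E$ is $O(1+|x|)$. By interpolation, a H\"older norm of small order also decays as a power of $|x|$.

Insert in $R_x$ a smooth cutoff in energy, equal to one near $I$. The part near $I$ is the Cauchy transform of the cutoff times $\varrho_x$, and the Cauchy transform preserves H\"older bounds. The other part is a Fourier coefficient of a uniformly smooth function of $p$. This proves the first two bounds, and the third follows from $\varrho>0$. Equality $|r_E(x)|=1$ with $x\ne0$ would confine the level set to a union of hyperplanes. Decay and compactness then give the last bound.

(2) We have $M_{xy}=\sum_{k\in\Z^d}R_{x-y+Lk}(w)$. The Combes--Thomas bound $|R_x(w)|\lesssim\gamma^{-1}e^{-c\gamma|x|}$ and $\gamma L\gtrsim L^{2\eps}$ give the first claim. By (1) and the Ward identity, $\sum_y|M_{xy}|^4\lesssim\rho^d+\rho^{-2c}/\gamma$ for $1\le\rho\le L$. Take $\rho\asymp\gamma^{-1/(2d)}$.

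(3) Put $E=\Re w$ and $\omega=\Re(w'-w)$. Let $\mathbf E$ denote the average over the lattice shell $\{p:|e(p)-E|\le\gamma\}$. Since $L^{-1}\ll\gamma\ll1$, this shell has $\asymp\gamma N$ points and approximates the surface measure above. In particular, $\mathbf E\sin^2p_1\gtrsim1$ and $\mathbf E(\cos p_1-\cos p_2)^2\gtrsim1$.

Let $b_j=2(\cos q_j-1)$, with average $\bar b$. Then
\[
\Delta(p):=e(p+q)-e(p)-\omega=-2\sum_j\sin q_j\sin p_j+\sum_j(b_j-\bar b)\cos p_j+\big(\tfrac12\bar b\,e(p)-\omega\big).
\]
The shell is invariant under reflections and permutations of the coordinates, so the three terms are orthogonal. Hence
\[
\mathbf E\Delta^2\gtrsim\sum_j\sin^2q_j+\sum_j(b_j-\bar b)^2+\mathbf E\big(\tfrac12\bar b\,e(p)-\omega\big)^2 .
\]
The first two sums are small only when $q$ is near $0$ or near $(\pi,\dots,\pi)$. In the latter case the last term is close to $(\Re w+\Re w')^2\gtrsim1$, because $0\notin I$. Near $q=0$ we have $\bar b=O(|q|^2)$. In all cases $\mathbf E\Delta^2\gtrsim|q|^2+\omega^2$.

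Since also $|\Delta|\lesssim|q|+|\omega|$, we have $|\Delta|\gtrsim|q|+|\omega|$ on a positive fraction of the shell. At those points the summand in (3) is $\gtrsim\gamma^{-2}\min(1,\Delta^2/\gamma^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:count}]
The Poisson smoothing of $\one_B$ at height $\eta$ differs from $\one_B$ at a point $\mu$ by $\lesssim\sum_{E\in\partial B}\eta/(\eta+|\mu-E|)$. Use $2|u_i(x)u_i(y)|\le u_i(x)^2+u_i(y)^2$ and the bound on $\Im G_{xx}$ at dyadic heights. The smoothing then changes the sum by $O(\eta\log N)$. The smoothed sum equals $\pi^{-1}\int_B\Im G_{xy}(E+\I\eta)\,\dd E$. Now apply the hypothesis and Lemma \ref{l:free}(1).
\end{proof}

\end{document}
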